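\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\title{THE GROUP OF HOLOMORPHIC AUTOMORPHISMS OF ${\mathbb C}^n$ IS SIMPLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\diff}{{\rm Diff}}
\newcommand{\Int}{{\rm Int}}
\newcommand{\I}{{\rm I}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bo}{{\mathbf o}}
\newcommand{\qed}{\hfill$\Box$\par\bigskip}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $n\geq 2$ the group of holomorphic automorphisms of
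$\C^n$ is simple as an abstract group. In fact, given any automorphism $f$
other than the identity, every automorphism is a product of boundedly many
conjugates of $f$ and $f^{-1}$, with a bound that depends only on $n$. In
particular, every automorphism of $\C^n$ is a finite composition of time-one
maps of complete holomorphic vector fields. We also show that the group of
orientation preserving real analytic diffeomorphisms of $\R^n$ is simple.

\noindent{\bf keywords:} holomorphic automorphisms, simple groups, normal
subgroups, Anders\'en--Lempert theory, Hurwitz moves
\end{abstract}

\section{Introduction}\label{intro}

Let $G=\Aut(\C^n)$ be the group of biholomorphic maps of $\C^n$ onto itself,
and denote the identity map by $\I$. For $n=1$ this is the solvable group of
affine maps. For $n\geq 2$ it is infinite dimensional, since it contains the
{\em shears}
$$(z',z_n)\mapsto (z',\,e^{\alpha(z')}z_n+\beta(z')),$$
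where $\alpha$ and $\beta$ are entire functions of $z'\in\C^{n-1}$, and their
linear conjugates, which are also called shears. The main result of this
paper, made quantitative in Theorem \ref{uniform}, determines the normal
subgroups of $G$. They are not assumed to be closed.

\begin{thm}\label{main}
For every $n\geq 2$, the only normal subgroups of $\Aut(\C^n)$ are $\{\I\}$
and $\Aut(\C^n)$.
\end{thm}

For an application, recall that by the work of Anders\'en and Lempert
\cite{An,AL} the shears generate a subgroup of $G$ that is dense but proper.
The time-one maps of all complete holomorphic vector fields generate a normal
subgroup, so by Theorem \ref{main} they generate $G$ itself, and no passage to
a limit is needed.

Simplicity theorems for groups of homeomorphisms and diffeomorphisms go back
to Anderson \cite{And}, Epstein \cite{Ep}, Thurston \cite{Th} and Mather
\cite{Ma}. For open manifolds with no restriction on supports, the normal
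subgroups were studied by Ling, McDuff \cite{McD} and Schweitzer \cite{Sch}.
Schweitzer's classification shows in particular that an orientation preserving
smooth diffeomorphism of $\R^n$ which is not the identity near any end normally
generates $\diff^\infty_+(\R^n)$. An analytic map other than $\I$ is never the
identity near an end, so one may hope that the analytic counterparts of this
group are simple. In the real case we shall deduce this from \cite{Sch} by
a short approximation argument. (For closed real analytic manifolds see
\cite{Ts}.)

\begin{thm}\label{real}
For every $n\geq 1$, the group $\diff^\omega_+(\R^n)$ of orientation preserving
real analytic diffeomorphisms of $\R^n$ is simple.
\end{thm}

The complex case cannot be reduced to the smooth one. The classical proofs do
not apply either, since they use maps with disjoint supports. Moreover, the
algebraic analogues point in the opposite direction. The Jacobian is a
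nontrivial character of the group of polynomial automorphisms of $\C^n$, and
Danilov \cite{Da} proved that for $n=2$ its kernel is not simple, although by a
theorem of Blanc \cite{Bl} this kernel has no nontrivial proper closed normal
subgroup. The plane Cremona group is not simple either \cite{CL}. What is
known about generating $G$ comes from Anders\'en--Lempert theory (see
\cite{FR} and the survey \cite{FK}) and concerns dense subgroups. The closest
result is that of Andrist and Wold \cite{AW}, who showed that a translation and
one further automorphism generate a dense subgroup. To my knowledge it was not
known whether $G$ is perfect.

The proof of Theorem \ref{main} has two parts. The analytic part shows that
every automorphism near $\I$ is a limit of products of a {\em fixed} number of
conjugates of $f^{\pm1}$, with all the conjugating maps {\em near} $\I$.
Repeating this approximation would give an infinite product. The combinatorial
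part uses the action of the braid group on factorizations to make the same
finitely many factors available again and again, and Baire's theorem then gives
exact factorizations. The results are stated in Section \ref{results}. The
theorems are deduced in Section \ref{theorems} from approximation results that
are proven in Section \ref{approx}.

\section{Definitions and Results}\label{results}

Except in the proof of Theorem \ref{real}, we suppose that $n\geq 2$. Products
of maps are compositions, and balls are Euclidean. We give $G$ the topology of
locally uniform convergence. The sets
$$U(K,\delta)=\{g\in G\ :\ |g(z)-z|<\delta \mbox{ for all } z\in K\},$$
with $K$ a closed ball and $\delta>0$, form a neighborhood base at $\I$.

The following consequence of Rouch\'e's theorem will be used without comment.
If injective holomorphic maps $g_\nu:\Omega\to\C^n$ converge locally uniformly
on an open set $\Omega\subseteq\C^n$ to an injective map $g$, then each compact
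subset of $g(\Omega)$ lies in $g_\nu(\Omega)$ for large $\nu$, and
$g_\nu^{-1}\to g^{-1}$ uniformly on it. In particular, the sequences in $G$
that converge to $\I$ locally uniformly on $\Omega$ form a group. It also
follows that $G$ is a topological group, and that $g\mapsto(g,g^{-1})$ embeds it
as a closed subset of a separable Fr\'echet space. Thus $G$ is a Polish group.

Throughout the paper we set
$$r=30(n+1)(n^2+n+10),\qquad N=112r+40.$$
No attempt has been made to make these numbers small.

\begin{thm}\label{uniform}
If $f\in G$ and $f\neq\I$, then every element of $G$ is a product of at most
$N$ conjugates of $f$ and $f^{-1}$.
\end{thm}

Taking $f$ to be a translation (which is a commutator of affine maps) or the map
$z\mapsto -z$, we obtain the following.

\begin{cor}
Every holomorphic automorphism of $\C^n$ is a product of at most $N$ time-one
maps of complete holomorphic vector fields. It is also a product of at most $N$
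commutators, and a product of at most $N$ involutions.
\end{cor}

Theorem \ref{uniform} rests on three propositions. Let $\tau$ be the
translation by $(1,0,\dots,0)$. Call $f\in G$ {\em universal} if the set
$\{\tau^{-j}f\tau^j : j\geq 1\}$ is dense in $G$. Such elements, analogous to
Birkhoff's universal entire functions, underlie the theorem of \cite{AW}. We
need to find them inside a given normal subgroup.

\begin{prop}\label{universal}
If $f\neq\I$, then some product of two conjugates of $f$ is universal.
\end{prop}

Note that {\em every neighborhood of $\I$ contains two elements that generate a
dense subgroup of $G$}, namely a small translation that has $\tau$ as a power,
and a suitable $\tau^{-j}f\tau^j$ with $f$ universal.

\begin{prop}\label{far}
Let $f$ be universal and let $O,W\subseteq G$ be nonempty open sets. Then for
every integer $j$ with $|j|$ sufficiently large there is $v\in O$ such that
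$\tau^jvfv^{-1}\tau^{-j}\in W$.
\end{prop}

For a fixed $f\in G$ and a subset $U\subseteq G$, put
$$S(U)=\{ufu^{-1}\cdot vf^{-1}v^{-1}\ :\ u,v\in U\},$$
and let $S(U)^j$ be the set of products of $j$ elements of $S(U)$. If $U$ is
nonempty, this set contains $\I$, is closed under inversion, and satisfies
\begin{equation}\label{conj}
wS(U)^jw^{-1}=S(wU)^j\qquad\mbox{for all } w\in G.
\end{equation}
The main analytic step is the following.

\begin{prop}\label{local}
{\bf Local Density Lemma.} If $f\neq \I$ and $U$ is a neighborhood of $\I$, then
the closure of $S(U)^r$ in $G$ is a neighborhood of $\I$.
\end{prop}

Besides standard facts about several complex variables, the proofs of these
propositions use three known theorems.

\begin{enumerate}
\item[(A)] (Anders\'en--Lempert \cite{AL}, in the form given in \cite{FR}; see
\cite[\S1]{FK}.) Every polynomial vector field on $\C^n$ is a finite sum of
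holomorphic vector fields that are complete in complex time.
\item[(B)] (Forstneri\v c--Rosay \cite[Theorem 2.1]{FR}.) Let $K\subset\C^n$ be
compact and let $\Phi_s$, $s\in[0,1]$, be a smooth isotopy of injective
holomorphic maps from a neighborhood of $K$ to $\C^n$, with $\Phi_0=\I$. If
every $\Phi_s(K)$ is polynomially convex, then $\Phi_1$ is a uniform limit on
$K$ of elements of $G$.
\item[(C)] (Kallin \cite{Ka}.) A union of at most three disjoint closed balls is
polynomially convex.
\end{enumerate}

The proof of Proposition \ref{local} squeezes large sets into a fixed ball, so
it does not apply to the group of holomorphic automorphisms with Jacobian one. I
do not know whether that group is simple.

\section{Proofs of the results on normal subgroups}\label{theorems}

In this section Propositions \ref{universal}, \ref{far} and \ref{local} are
taken for granted. Fix a universal element $f\in G$.

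A {\em letter} is an element $x=(u,\epsilon)$ of $\Lambda=G\times\{1,-1\}$. It
is {\em positive} if $\epsilon=1$. For $g\in G$ we put
$$\pi(x)=uf^\epsilon u^{-1},\qquad \bar x=(u,-\epsilon),\qquad
g\cdot x=(gu,\epsilon).$$
A {\em word} $\bx=x_1\cdots x_\ell$ is a point of the Polish space
$\Lambda^\ell$; letters are never cancelled. Its {\em value} is
$\pi(\bx)=\pi(x_1)\cdots\pi(x_\ell)$. We write
$\bar\bx=\bar x_\ell\cdots\bar x_1$ and let $G$ act on words letter by letter,
so that $\pi(g\cdot\bx)=g\pi(\bx)g^{-1}$.

A {\em pair} is a word $x\bar y$ with $x$ and $y$ positive. Let $P\cong G^2$ be
the space of pairs and $P^m$ the space of concatenations of $m$ pairs. A pair is
{\em null} if $x=y$, and a {\em null word} is a concatenation of null pairs. The
group $G$ acts transitively on null pairs. The standard null pair is
$\bo=(\I,1)(\I,-1)$. Proposition \ref{local} says that for every neighborhood
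$O$ of $\bo^r$ in $P^r$, the closure of $\pi(O)$ is a neighborhood of $\I$.

Consider the following two {\em moves}, applied to two adjacent letters or to
one letter of a word:
$$xy\ \longmapsto\ (\pi(x)\cdot y)\,x,\qquad\qquad
(u,\epsilon)\ \longmapsto\ (uf,\epsilon).$$
The first is the classical Hurwitz move. Each move, performed at a given
position, is a homeomorphism of $\Lambda^\ell$ that preserves $\pi$ and commutes
with the action of $G$. Two words are {\em equivalent}, written $\bx\sim\by$, if
they lie in the same orbit of the group generated by these homeomorphisms. The
following rules are familiar from the theory of Hurwitz moves.

\begin{lem}\label{rules}
1. For all words $\bx,\by$ we have $\bx\by\sim(\pi(\bx)\cdot\by)\bx$. In
particular, a null subword can be moved to any position without changing any
letter.

2. Every word $\bx\bar\bx$ is equivalent to a null word.

3. Let $\bz$ be a null pair occurring in a word, and let $g$ belong to the group
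generated by the values of the other letters. Replacing $\bz$ by $g\cdot\bz$
gives an equivalent word.
\end{lem}

\noindent{\bf Proof.} For (1), move the letters of $\bx$ across $\by$, starting
with the last one. If $x=(u,1)$, then $x\bar x\sim(uf,-1)\,x\sim\bar xx$. So the
two middle letters of $\bx\bar\bx$ can be made into a null pair and moved to the
end, and (2) follows by induction. For any letter $y$, part (1) gives
$y\bz\sim(\pi(y)\cdot\bz)y\sim y(\pi(y)\cdot\bz)$. Since null pairs move freely
and moves are reversible, this implies (3). \qed

The next lemma compresses many commutators into one by means of a large
translation, in the spirit of the displacement arguments of \cite{BIP}. Since we
cannot make maps commute, we make the two halves of a word cancel instead.

\begin{lem}\label{shorten}
Let $M$ be even. For a dense set of words $\bx\in P^M$ there are a pair
$\by\in P$ and null words $\bz\in P^{M+1}$ and $\bz'\in P^{2M}$ such that
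$\bx\bz\sim\by\bz'$.
\end{lem}

\noindent{\bf Proof.} Let $M=2\ell$. Any word in $P^M$ can be written as
$$\bx=\prod_{i=1}^{\ell}(e_i\cdot y_i)\,\bar y_i\
\prod_{i=\ell}^{1}(e'_i\cdot y'_i)\,\bar y'_i,$$
where $e_i,e_i'\in G$, the letters $y_i,y_i'$ are positive, and the index
decreases in the second product. We modify this word by an arbitrarily small
amount.

Apply Proposition \ref{far} $2\ell$ times, with exponents $j$ and $-j$ for one
large $j$, and put $w=\tau^j$. After a small change of the letters $y_i$ and
$y_i'$, the element $w\pi(y_i)w^{-1}$ is close to $e_i'$ and
$w^{-1}\pi(y'_i)w$ is close to $e_i$, for every $i$. These are open conditions on
$w$, and the conjugacy class of $f$ is dense. So, keeping $y_i$ and $y_i'$
fixed, we may change $w$ slightly to have $w=\pi(x_0)$ for a positive letter
$x_0$. Finally replace $e'_i$ by $w\pi(y_i)w^{-1}$ and $e_i$ by
$w^{-1}\pi(y'_i)w$. With $x_i=w^{-1}\cdot y_i'$, the modified word is
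$$\bx=\prod_{i=1}^{\ell}(\pi(x_i)\cdot y_i)\,\bar y_i\
\prod_{i=\ell}^{1}w\cdot\big((\pi(y_i)\cdot x_i)\,\bar x_i\big).$$

Let $\bz$ consist of the $M+1$ null pairs $x_0\bar x_0$, $x_i\bar x_i$ and
$w\cdot(y_i\bar y_i)$, $1\leq i\leq\ell$. One Hurwitz move gives
$(\pi(x_i)\cdot y_i)\,x_i\bar x_i\,\bar y_i\sim x_iy_i\bar x_i\bar y_i$, and the
same holds with $x_i$ and $y_i$ exchanged. Put
$\bp=\prod_{i=1}^\ell x_iy_i\bar x_i\bar y_i$, so that
$\bar\bp=\prod_{i=\ell}^1y_ix_i\bar y_i\bar x_i$. By Lemma \ref{rules}(1),
$$\bx\bz\ \sim\ \bp\,(w\cdot\bar\bp)\,x_0\bar x_0\ \sim\
\bp\,x_0\,\bar\bp\,\bar x_0\ \sim\ (\pi(\bp)\cdot x_0)\,\bp\bar\bp\,\bar x_0.$$
By Lemma \ref{rules}(2), $\bp\bar\bp$ is equivalent to a null word
$\bz'\in P^{2M}$. Take $\by=(\pi(\bp)\cdot x_0)\,\bar x_0$. \qed

We have no control over the null words $\bz$ and $\bz'$ in Lemma \ref{shorten}.
The following lemma makes up for this.

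\begin{lem}\label{reposition}
Let $\X$ be a closed set of words of a fixed length that is a union of
equivalence classes. Let $\bx$ be a word and let $\bz,\bz'$ be null words of
equal length. If $\bt\,\bx\,\bz\in\X$ for all $\bt\in P^{2r}$, then
$\bo^{2r}\bx\,\bz'\in\X$.
\end{lem}

\noindent{\bf Proof.} Write $\bz=\bz_1\cdots\bz_\ell$ and
$\bz'=(g_1\cdot\bz_1)\cdots(g_\ell\cdot\bz_\ell)$, where the $\bz_i$ are null
pairs. Let $O\subseteq P^r$ be a neighborhood of $\bo^r$ and let $W_i$ be an open
neighborhood of $g_i$. By Proposition \ref{local} the closure of $\pi(O)$ is a
neighborhood of $\I$, so it contains two elements that generate a dense
subgroup. The condition that two elements generate a group meeting each of
$W_1,\dots,W_\ell$ is open. Hence there are $\bt_1,\bt_2\in O$ such that the
group generated by $\pi(\bt_1)$ and $\pi(\bt_2)$ contains elements
$\gamma_i\in W_i$. By the hypothesis and Lemma \ref{rules}(3),
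$$\bt_1\bt_2\,\bx\,(\gamma_1\cdot\bz_1)\cdots(\gamma_\ell\cdot\bz_\ell)\in\X.$$
As $O$ and the $W_i$ shrink, these words converge to $\bo^{2r}\bx\,\bz'$. \qed

Now set
$$m=4r+2,\qquad M=m+r,\qquad k=4r+1+2M=14r+5.$$
The number $M$ is even, because $r$ is. Let $\X\subseteq\Lambda^{2k}$ be the
closure of the set of all words equivalent to some $\bx\,\bo^{k-m}$ with
$\bx\in P^m$. Since the moves are homeomorphisms, $\X$ is a union of equivalence
classes. The key point is that $r$ more pairs can be varied freely without
leaving $\X$.

\begin{lem}\label{recycle}
For every $\bx\in P^M$, the word $\bx\,\bo^{k-M}$ belongs to $\X$.
\end{lem}

\noindent{\bf Proof.} Since $\X$ is closed, we may suppose that
$\bx\bz\sim\by\bz'$ as in Lemma \ref{shorten}. Fix $\bt\in P^{2r}$. For every
$\bt'\in P^{2r}$, the word $\bt'\,\bt\,\by\,\bo^{2M}$ belongs to $\X$, because
$4r+1\leq m$. Lemma \ref{reposition} gives $\bo^{2r}\,\bt\,\by\,\bz'\in\X$, and
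therefore the equivalent word $\bt\,\bo^{2r}\bx\,\bz$ is in $\X$. This holds for
every $\bt\in P^{2r}$, so a second application of Lemma \ref{reposition} gives
$\bo^{4r}\bx\,\bo^{M+1}\in\X$. This word is equivalent to $\bx\,\bo^{k-M}$. \qed

\noindent{\bf Proof of Theorems \ref{main} and \ref{uniform}.} First let $f$ be
universal, as above. We claim that $\pi(O)$ is somewhere dense in $G$ for every
nonempty relatively open subset $O$ of $\X$. By the definition of $\X$, after
applying moves to $O$ (which does not change $\pi(O)$) we may suppose that $O$
contains a word $\bx\,\bo^{k-m}$ with $\bx\in P^m$. By Lemma \ref{recycle}, the
words $\bx\,\bt\,\bo^{k-M}$ with $\bt\in P^r$ all lie in $\X$, so they lie in $O$
when $\bt$ is near $\bo^r$. Their values are $\pi(\bx)\pi(\bt)$. By Proposition
\ref{local}, the closure of $\pi(O)$ is a neighborhood of $\pi(\bx)$, which proves
the claim.

Let $E=\pi(\Lambda^{2k})$, the set of products of $2k$ conjugates of $f^{\pm1}$.
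If $E$ were covered by countably many closed nowhere dense sets, then by Baire's
theorem the preimage of one of them would have nonempty interior in the Polish
space $\X$, contrary to the claim. So $E$ is not meager.

The rest is the usual topological zero-one law. As a continuous image of a Polish
space, $E$ has the Baire property \cite[21.6]{Ke}, so it is comeager in some
nonempty open set $W$. Being invariant under conjugation, it is comeager in the
union of the conjugates of $W$. This union is open, and it is dense because it
contains the conjugacy class of $f$. Thus $E$ is comeager in $G$. For any
$h\in G$ the sets $E$ and $hE$ must then meet, so $h\in EE^{-1}$ is a product of
$4k$ conjugates of $f^{\pm1}$.

For an arbitrary $f\neq\I$, apply this to the universal element given by
Proposition \ref{universal}. Every element of $G$ is then a product of $8k=N$
conjugates of $f^{\pm1}$. \qed

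\noindent{\bf Proof of Theorem \ref{real}.} We use the strong Whitney $C^1$
topology, in which the diffeomorphisms of $\R^n$ form an open set of maps and a
topological group. By Whitney's theorem \cite{Wh}, analytic maps are dense. The
approximation can also preserve the $1$-jets at finitely many points: approximate
several small compactly supported perturbations of the map, whose jets at these
points surround the given ones, and take a convex combination.

Let $H$ be a normal subgroup of $\diff^\omega_+(\R^n)$ containing some $f\neq\I$,
let $h\in\diff^\omega_+(\R^n)$, and put $\lambda(x)=x/2$. By
\cite[Theorem 1.1]{Sch}, every element of a proper normal subgroup of
$\diff^\infty_+(\R^n)$ is the identity near some end of $\R^n$. The analytic map
$f$ does not have this property, so
$$\lambda=(u_1f^{\pm1}u_1^{-1})\cdots(u_\ell f^{\pm1}u_\ell^{-1})\,h$$
for some $u_i\in\diff^\infty_+(\R^n)$. Replace each $u_i$ by a close analytic
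approximation, preserving the finitely many $1$-jets that determine the $1$-jet
of this product at $0$. The product becomes an element $g\in Hh$ with $g(0)=0$,
$Dg(0)=\lambda$, and $\|Dg\|<2/3$ everywhere.

By Poincar\'e's linearization theorem there is an analytic germ $\psi$, tangent to
the identity at $0$, with $\psi g=\lambda\psi$. All orbits of $g$ tend to $0$, so
the formula $\psi=\lambda^{-j}\psi g^j$ extends $\psi$ to an analytic
diffeomorphism of $\R^n$ onto $\R^n$. Thus every coset $Hh$ contains a conjugate
of $\lambda$. Taking $h=\I$ shows that $\lambda\in H$, and then every coset equals
$H$. \qed

\section{Proofs of the approximation results}\label{approx}

Nothing from Section \ref{theorems} is used here. We begin with a well-known
consequence of (B) and (C).

\begin{lem}\label{balls}
Let $B_i$ be two or three disjoint closed balls, and let $g_i\in G$ be such that
the sets $g_i(B_i)$ lie in disjoint closed balls. Then there are elements of $G$
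that approximate $g_i$ on $B_i$, for all $i$ at once, as closely as desired.
\end{lem}

\noindent{\bf Proof.} Each $g\in G$ is joined to an affine map by the path
$g(0)+s^{-1}(g(sz)-g(0))$, and hence to $\I$. Choose smooth paths $g_{i,s}$ in $G$
from $\I$ to $g_i$. By composing with translations, arrange that for each $s$ they
take the centers of the $B_i$ to distinct points. Now shrink each $B_i$ to a very
small concentric ball, apply $g_{i,s}$, and then undo the shrinking in the source.
This is an isotopy from the inclusion to the map given by $g_i$ on $B_i$. At each
time the images of the $B_i$ are polynomially convex and lie in disjoint closed
balls. By (C) and the Oka--Weil theorem their union is polynomially convex, so (B)
applies. \qed

\noindent{\bf Proof of Proposition \ref{universal}.} Write
$F=u_2fu_2^{-1}u_1fu_1^{-1}$. For a nonempty open set $W\subseteq G$, the set of
$(u_1,u_2)\in G^2$ such that $\tau^{-j}F\tau^j\in W$ for some $j\geq1$ is open. By
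Baire's theorem it suffices to show that it is dense. So let $v_1,v_2,g\in G$ and
closed balls $K,D$ be given. We must find $j$, and $u_i$ close to $v_i$ on $K$,
such that $\tau^{-j}F\tau^j$ is close to $g$ on $D$.

Since $f$ is not the identity on any nonempty open set, there is a point
$q\notin K\cup f^{-1}(K)$ with $f(q)\neq q$. Take closed balls $B_1$ and $B_2$
centered at $q$ and $f(q)$ so that $K,B_1,B_2$ are disjoint. Take an affine
$\alpha\in G$ with $\alpha(D)\subset\Int(B_1)$ and $f\alpha(D)\subset\Int(B_2)$.
For a fixed large $j$, Lemma \ref{balls} gives $u_1,u_2\in G$ that approximate the
following maps as closely as we wish:
$$\begin{array}{c|ccc}
 & \mbox{on }K & \mbox{on }B_1 & \mbox{on }B_2\\ \hline
u_1 & v_1 & \tau^j\alpha^{-1} & \tau^{2j}\alpha^{-1}f^{-1}\\
u_2 & v_2 & \tau^{2j}\alpha^{-1} & \tau^{j}g\,\alpha^{-1}f^{-1}
\end{array}$$
On a neighborhood of $D$, the map $u_1fu_1^{-1}\tau^j$ is then close to
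$\tau^{2j}$ and $u_2fu_2^{-1}\tau^{2j}$ is close to $\tau^jg$. Hence
$\tau^{-j}F\tau^j$ is close to $g$ on $D$. \qed

\noindent{\bf Proof of Proposition \ref{far}.} There are $v_0\in O$ and a closed
ball $K$ such that $O$ contains every automorphism sufficiently close to $v_0$ on
$K$. Choose a nonempty open set $W'$ and a neighborhood $U(D,\delta)$ such that
$gW'g^{-1}\subseteq W$ for all $g\in U(D,\delta)$. As $G$ has no isolated points,
$\tau^{-i}f\tau^i\in W'$ for infinitely many $i$. Fix such an $i$ with
$\tau^i(D)\cap K=\emptyset$.

When $|j|$ is large, $v_0(K)$ and $\tau^{-j}(D)$ lie in disjoint closed balls.
Lemma \ref{balls} then gives $v\in O$ so close to $\tau^{-j-i}$ on $\tau^i(D)$
that $g=\tau^jv\tau^i$ is in $U(D,\delta)$. Thus
$\tau^jvfv^{-1}\tau^{-j}=g(\tau^{-i}f\tau^i)g^{-1}\in W$. \qed

The rest of the section is devoted to Proposition \ref{local}. Fix $f\neq\I$ and
put
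$$T(U)=S(U)^{30(n+1)}.$$
We first prove an infinitesimal version of the proposition, then a version on a
fixed ball, and finally pass from that ball to arbitrary compact sets.

Let $\g$ be the Lie algebra of entire vector fields on $\C^n$, with the topology
of locally uniform convergence. By a {\em curve} we mean a family $\gamma_s\in G$,
with $s$ in a disk about $0\in\C$, such that $\gamma_0=\I$ and $\gamma_s(z)$ is
holomorphic in $(s,z)$. Its {\em velocity} is the field
$\partial_s\gamma_s|_{s=0}\in\g$. Products and inverses of curves are curves, and
velocities add under products. By (A), every polynomial vector field is the
velocity of a curve.

\begin{lem}\label{velocities}
For every neighborhood $U$ of $\I$, the velocities of curves in $T(U)$ are dense
in $\g$.
\end{lem}

\noindent{\bf Proof.} All neighborhoods in this proof are open. Let $\s_j(U)$ be
the closure of the set of velocities of curves in $S(U)^j$, and let
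$\s_j=\bigcap_U\s_j(U)$. These sets are stable under multiplication by complex
numbers, and $\s_i(U)+\s_j(U)\subseteq\s_{i+j}(U)$. If $w\in U$, then $w^{-1}U$ is
a neighborhood of $\I$, so (\ref{conj}) gives
\begin{equation}\label{push}
w_*\s_j\subseteq\s_j(U)\qquad\mbox{for } w\in U.
\end{equation}
Let $Z\in\s_j$ and let $\beta_s$ be a curve with velocity $X$. By (\ref{push}),
$(Z-\beta_{s*}Z)/s\in\s_{2j}(U)$ for small $s\neq0$, and this field tends to
$[X,Z]$. Since polynomial fields are dense, we conclude that
\begin{equation}\label{bracket}
[\g,\s_j]\subseteq\s_{2j}.
\end{equation}
The curve $\beta_sf\beta_s^{-1}f^{-1}$ shows that $X-f_*X\in\s_1$ for every
polynomial field $X$. Only $\I$ preserves all the constant fields and the field
$\sum z_i\partial/\partial z_i$, so $\s_1$ contains a field $Z\neq0$.

We now use identities of the kind used to describe ideals in Lie algebras of
vector fields (cf.\ \cite{Gr}), keeping count of the terms. Choose a coordinate
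function $\zeta$ with $Z\zeta\not\equiv0$. Since
$Z^2(\zeta^2)=2\zeta Z^2\zeta+2(Z\zeta)^2$, one of the functions $\xi=\zeta$ or
$\xi=\zeta^2$ satisfies $Z^2\xi\not\equiv0$. Put $\eta=Z\xi$ and $Y=(Z\eta)Z$. By
(\ref{bracket}), $\eta Z=[Z,\xi Z]\in\s_2$. Hence for every entire function
$\varphi$,
$$2\varphi Y=[Z,\varphi\eta Z]-[\eta Z,\varphi Z]\in\s_2+\s_4\subseteq\s_6.$$
The function $\chi=Y\zeta=(Z\eta)(Z\zeta)$ is not identically zero, and for every
$X\in\g$,
$$\chi X=[Y,\zeta X]-[\zeta Y,X]-(X\zeta)Y\in\s_{12}+\s_{12}+\s_6\subseteq\s_{30}.$$

There are translations $w_0,\dots,w_n\in U$ such that the functions
$\chi_i=\chi\circ w_i^{-1}$ have no common zero. Indeed, an analytic set has
countably many irreducible components, and almost every translate of $\chi$ is
nonzero at a chosen point of each of them. So each new translate lowers the
dimension of the common zero set. By Cartan's Theorem B, $1=\sum\chi_i\varphi_i$
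for some entire functions $\varphi_i$. By (\ref{push}),
$\chi_i\g\subseteq\s_{30}(U)$, so $\g=\s_{30(n+1)}(U)$. \qed

\begin{lem}\label{bounded}
For every neighborhood $U$ of $\I$ and every bounded set $B\subset\C^n$, there is
a neighborhood $V$ of $\I$ such that each $h\in V$ is a uniform limit on $B$ of
elements of $T(U)^{n^2+n+2}$.
\end{lem}

\noindent{\bf Proof.} We use the classical linearization of a contraction (see
\cite{RR}). Choose $U'=U(K,\delta)$ with $\delta<1$ and $U'U'\subseteq U$. Let
$B_R$ be the closed ball of radius $R$ about $0$, with $R\geq1$ so large that
$B\cup K\subseteq B_R$. By Lemma \ref{velocities} there is a curve in $T(U')$
whose velocity is close to $-\sum z_i\partial/\partial z_i$. Evaluating it at a
small $\epsilon\in(0,1/2)$, we get $t\in T(U')$ with
\begin{equation}\label{contract}
t(z)=(1-\epsilon)z+\epsilon\rho(z),\qquad |\rho|<\tfrac1{10}\ \mbox{ and }\
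\|D\rho\|<\tfrac1{10}\ \mbox{ on } B_{3R}.
\end{equation}
Then $t$ maps $B_{3R}$ into its interior with Lipschitz constant
$\kappa=1-0.9\epsilon$. Let $q$ be its fixed point in this ball and let
$A=Dt(q)$. Since $\|A^{-1}\|\leq(1-1.1\epsilon)^{-1}$, we have
$\theta:=\kappa^2\|A^{-1}\|<1$.

Suppose first that $h$ is near $\I$ and has the same $1$-jet as $\I$ at $q$. Then
$th$ also satisfies (\ref{contract}), with another $\rho$, and it has the same
$1$-jet as $t$ at $q$. Its second derivatives on $B_{3R}$ are bounded independently
of $h$. By Taylor's formula, the automorphisms
$\psi_{h,j}(z)=A^{-j}((th)^j(z)-q)$ satisfy
$|\psi_{h,j+1}-\psi_{h,j}|\leq C\theta^j$ on $B_{3R}$, with $C$ independent of $h$
and $j$. So they converge uniformly on $B_{3R}$ to a map $\psi_h$, and
$\psi_h\to\psi_\I$ uniformly as $h\to\I$. The map $\psi_h$ is injective on
$\Int(B_{3R})$, being a limit of injective maps with $D\psi_h(q)=\I$.

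Consequently, if $h$ is sufficiently near $\I$, the map $u=\psi_h^{-1}\psi_\I$ is
defined on $B_{2R}$ and moves its points by less than $\delta/2$. In particular
$B_R\subset u(\Int(B_{2R}))$. The automorphisms
$$u_j=\psi_{h,j}^{-1}\,\psi_{\I,j}=(th)^{-j}t^j$$
converge to $u$ uniformly on $B_{2R}$, so $u_j\in U'$ for large $j$. By
(\ref{conj}), the element
$$t^{-1}\cdot u_jtu_j^{-1}=h\,u_{j+1}u_j^{-1}$$
then belongs to $T(U)^2$, and it tends to $h$ uniformly on $B_R$.

For the general case let $d=n^2+n$. By Lemma \ref{velocities} there are curves
$\gamma^1,\dots,\gamma^d$ in $T(U)$ whose velocities have linearly independent
$1$-jets at $q$. By the inverse function theorem, each $h$ near $\I$ has the same
$1$-jet at $q$ as some $g=\gamma^1_{s_1}\cdots\gamma^d_{s_d}\in T(U)^d$, and
$g\to\I$ as $h\to\I$. Apply the first case to $g^{-1}h$. \qed

The neighborhood $V$ in Lemma \ref{bounded} depends on $B$, and we must remove this
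dependence. From now on fix $U$, and fix $U'=U(K,\delta)$ with $U'U'\subseteq U$. A
{\em transporter} is an automorphism $c$ together with an expression
$$c=t^pat^{-p},\qquad a,t\in T(U'),\quad p\geq1.$$
Its {\em track} is the compact set $\bigcup_{j=0}^p\big(t^j(K)\cup ct^j(K)\big)$. A
transporter may be very far from $\I$. Nevertheless, an error that is small near
its track can be conjugated by it at a cost that does not depend on $p$.

\begin{lem}\label{transport}
Let $e_\nu\in G$ converge to $\I$ locally uniformly on an open set $\Omega$, and
let $c$ be a transporter with track in $\Omega$. Then for large $\nu$,
$$e_\nu=d_\nu\cdot c^{-1}e_\nu c\qquad\mbox{with } d_\nu\in T(U)^4.$$
\end{lem}

\noindent{\bf Proof.} We omit the index $\nu$. The sequence $d=ec^{-1}e^{-1}c$
converges to $\I$ locally uniformly on $\Omega\cap c^{-1}(\Omega)$, and this open
set contains $t^j(K)$ for $0\leq j\leq p$. As $p$ is fixed, the sequences
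$$v=(dt)^{-p}t^p=(t^{-1}d^{-1}t)(t^{-2}d^{-1}t^2)\cdots(t^{-p}d^{-1}t^p)$$
and
$$w=(dt)^{-p}e\,t^p=v\,(t^{-p}et^p)$$
converge to $\I$ near $K$. Hence $v,w\in U'$ for large $\nu$. Now
$$dt=(ec^{-1}e^{-1})(ct)=(et^p)\,a^{-1}(et^p)^{-1}\cdot t^p(at)t^{-p}.$$
Conjugating by $(dt)^{-p}$ leaves the left side unchanged and gives
$dt=wa^{-1}w^{-1}\cdot v(at)v^{-1}$. Therefore
$$d=(wa^{-1}w^{-1})(vav^{-1})(vtv^{-1})\,t^{-1},$$
and by (\ref{conj}) each of the four factors is in $T(U)$. \qed

It remains to construct transporters that shrink large sets and have controlled
tracks. Move the origin of $\C^n$ so that $K$ lies in the product of half-planes
$$Q=\{z\in\C^n\ :\ {\rm Re}\,z_i>0\mbox{ for all } i\}.$$

\begin{lem}\label{squeeze}
There is an open ball $B$, depending only on $K$, such that the following hold.

1. For every compact $D\subset Q$ there is a transporter $c$ with track in $B$ such
that $c(D)\subset B$.

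2. For every compact $D\subset\C^n$ there is a transporter $c$ with track in $Q$
such that $c(D)\subset Q$.
\end{lem}

\noindent{\bf Proof.} In case (1) let
$Y=\sum(z_i+\sqrt{-1}\,z_i^2)\,\partial/\partial z_i$. In the coordinates
$\zeta_i=1/z_i$, which also range over the right half-plane, its flow $\phi_s$ is
$$\zeta_i\ \longmapsto\ e^{-s}(\zeta_i+\sqrt{-1})-\sqrt{-1}.$$
So $\phi_s$ is defined on $Q$ for all real $s$ and preserves $Q$. Locally uniformly
on $Q$, it tends to $0$ as $s\to-\infty$ and to the point
$(\sqrt{-1},\dots,\sqrt{-1})$ as $s\to+\infty$. Let $B$ be an open ball that
contains this point and the bounded set $\bigcup_{s\geq0}\phi_s(K)$. Put
$\Omega=B$ and $\Omega'=Q$. In case (2) let $Y=\sum z_i\partial/\partial z_i$, with
flow $\phi_s(z)=e^sz$, and put $\Omega=Q$ and $\Omega'=\C^n$.

In both cases $\phi_s$ is a real flow on $\Omega'\supset K\cup D$ that preserves $Q$
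and tends to $0$ locally uniformly on $\Omega'$ as $s\to-\infty$. Furthermore
$\phi_s(K)\subset\Omega$ for all $s\geq0$, and each compact subset of $Q$ is carried
into $\Omega$ by $\phi_s$ for all large $s$.

The set $L=\{0\}\cup\bigcup_{s\leq0}\phi_s(K)$ is compact and lies in the closure of
$Q$. By Lemma \ref{velocities} there is a curve in $T(U')$ such that every component
of its velocity has positive real part on $L$. Evaluating it at a small positive
time gives $a\in T(U')$ with $a(L)\subset Q$. Choose a compact neighborhood $L'$ of
$L$ with $a(L')\subset Q$, and then $\sigma>0$ so large that
$\phi_{-\sigma}(D)\subset L'$ and $\phi_\sigma a(L')\subset\Omega$. The compact sets
\begin{equation}\label{sets}
\bigcup_{0\leq s\leq\sigma}\phi_s(K),\qquad
\bigcup_{0\leq s\leq\sigma}\phi_\sigma a\phi_{s-\sigma}(K),\qquad
\phi_\sigma a\phi_{-\sigma}(D)
\end{equation}
are then contained in $\Omega$.

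Keeping $a$ and $\sigma$ fixed, take curves $\gamma^\mu$ in $T(U')$ whose velocities
converge to $Y$ as $\mu\to\infty$. Put $t_\mu=\gamma^\mu_{\sigma/p_\mu}$, where the
integers $p_\mu\to\infty$ are so large that
$(p_\mu/\sigma)(t_\mu^{\pm1}-\I)\to\pm Y$ locally uniformly. By the convergence of
Euler's method (Gronwall's inequality),
$$\max_{|j|\leq p_\mu}\ \sup_{z\in C}\
|t_\mu^j(z)-\phi_{j\sigma/p_\mu}(z)|\ \longrightarrow\ 0$$
for every compact $C\subset\Omega'$. Let $t=t_\mu$ and $p=p_\mu$ with $\mu$ large,
and let $c=t^pat^{-p}$. For $0\leq j\leq p$, the sets $t^j(K)$,
$ct^j(K)=t^pat^{j-p}(K)$ and $c(D)$ lie in arbitrarily small neighborhoods of the
three sets (\ref{sets}), and hence in $\Omega$. \qed

\noindent{\bf Proof of Proposition \ref{local}.} Let $B$ be the ball of Lemma
\ref{squeeze} and let $V$ be given by Lemma \ref{bounded} for $U$ and $B$. We show
that $V$ lies in the closure of $T(U)^{n^2+n+10}=S(U)^r$. Take $h\in V$ and an
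arbitrary compact set $D\subset\C^n$.

By Lemma \ref{squeeze}(2) there is a transporter $c_2$ such that the union $D_1$ of
its track and $c_2(D)$ lies in $Q$. By Lemma \ref{squeeze}(1) there is a transporter
$c_1$ with track in $B$ such that $c_1(D_1)\subset B$. Choose
$g_\nu\in T(U)^{n^2+n+2}$ converging to $h$ on $B$, and put
$$e_\nu=g_\nu^{-1}h,\qquad e'_\nu=c_1^{-1}e_\nu c_1,\qquad
e''_\nu=c_2^{-1}e'_\nu c_2.$$
These three sequences converge to $\I$ locally uniformly on $B$, on
$c_1^{-1}(B)\supset D_1$, and on $c_2^{-1}c_1^{-1}(B)\supset D$, respectively. Two
applications of Lemma \ref{transport} give $e_\nu=d_\nu e'_\nu$ and
$e'_\nu=d'_\nu e''_\nu$ with $d_\nu,d'_\nu\in T(U)^4$, for large $\nu$. Thus
$$h\,(e''_\nu)^{-1}=g_\nu d_\nu d'_\nu\in T(U)^{n^2+n+10},$$
and this sequence converges to $h$ uniformly on $D$. \qed

\end{document}
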